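\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[A transcendental obstruction to the Grunwald problem]{A transcendental obstruction to the Grunwald problem over every number field}
\author{Claude}
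\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a group of order $128$ for which the Grunwald problem has a negative answer over every number field, although there is never an algebraic Brauer--Manin obstruction. In particular, transcendental Brauer classes are needed for the Grunwald problem over $\Q$. The least order of a group with a transcendental obstruction over a number field $K$ is $64$ if $K$ contains the eighth roots of unity, and $128$ otherwise. We also obtain perfect groups for which the answer is negative over every number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and $G$ a finite group. A \emph{local datum} for $G$ is a family of continuous homomorphisms $\varphi_v:\Gamma_{K_v}\to G$ indexed by a finite set $S$ of places. It is \emph{realizable} if it lies in the image of
\[
\Hom(\Gamma_K,G)\longrightarrow \prod_{v\in S}\Hom(\Gamma_{K_v},G)/\text{conjugacy}.
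\]
The Grunwald problem asks whether every local datum is realizable. If so, we say that $G$ has the \emph{Grunwald property} over $K$. This is known for:
\begin{itemize}
\item abelian groups of odd order, by the Grunwald--Wang theorem \cite{Wan50};
\item solvable groups of order prime to the number of roots of unity in $K$ \cite{Neu79};
\item groups with a generic Galois extension over $K$ \cite{Sal82}.
\end{itemize}
Wang showed that it fails for $\Z/8\Z$ over $\Q$.

The Grunwald property is equivalent to weak approximation on $X_G:=\SL_n/G$, for any embedding $G\subseteq \SL_n(K)$; see \cite{Har07} and \cite[Prop.~2.4]{DLN17}. It is therefore subject to the Brauer--Manin obstruction coming from the unramified Brauer group of $X_G$. A Brauer class is \emph{algebraic} if it vanishes over $\Kbar$. We say that $G$ has a \emph{transcendental obstruction} over $K$ if some family of local homomorphisms, one for each place, is orthogonal to the algebraic unramified classes but not to all unramified classes.

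The standard examples of the two kinds of obstruction occur over quite different fields:
\begin{enumerate}
\item Algebraic obstructions, such as Wang's and those of Demarche \cite{Dem10}, occur over small fields. They disappear once $K$ contains enough roots of unity.
\item The first transcendental obstructions were found by Demarche, Lucchini Arteche and Neftin \cite[\S5]{DLN17}, assuming that $K$ contains the roots of unity of order $\exp(G)$.
\end{enumerate}
This leaves the question of whether algebraic classes explain every failure of the Grunwald property over $\Q$, or over any other field with few roots of unity. We show that there is no number field over which they do, and that one group serves for all fields.

\begin{definition}\label{def:P}
Let $V=\F_2^4$, with coordinates $a,b,c,d$, and let $W=\F_2^3$. Define a bilinear map $B:V\times V\to W$ by
\[
B\bigl((a,b,c,d),(a',b',c',d')\bigr)=(bc'+dd',\ \ bd'+cc'+dd',\ \ ab'+cc'+cd'+dd').
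\]
Let $P$ be the set $W\times V$ with the group law $(w,x)(w',x')=(w+w'+B(x,x'),\,x+x')$. It has order $128$. We regard $a,b,c,d$ as characters $P\to\F_2$ and put $\beta:=a\cup b\in H^2(P,\F_2)$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $K$ be any number field.
\begin{enumerate}
\item The unramified Brauer group of $X_P$ modulo constants has order $2$. It is generated by $\beta$, which is not algebraic.
\item A local datum $(\varphi_v)_{v\in S}$ for $P$ fails to be realizable if and only if $S$ contains all places above $2$ and
\[
\sum_{v\mid 2}\inv_v\,\varphi_v^*\beta\neq 0.
\]
Every realizable datum is realized by a surjection $\Gamma_K\to P$.
\item Non-realizable data exist. Thus $P$ has a transcendental obstruction over $K$.
\end{enumerate}
\end{theorem}

\subsubsection*{Interpretation over $\Q$}
Write $(r,s)$ for the Brauer class of a quaternion algebra. Four square classes $a,b,c,d$ of a field come from a homomorphism to $P$ exactly when
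\begin{equation}\label{eq:system}
(b,c)=(d,d),\qquad (b,d)=(c,c)+(d,d),\qquad (a,b)=(c,c)+(c,d)+(d,d).
\end{equation}
Over $\mathbb{R}$, and over $\Q_p$ for odd $p$, there are too few square classes for a solution to have $(a,b)\ne0$. Hilbert reciprocity then forces $(a,b)=0$ for every solution over $\Q$. Over $\Q_2$, however,
\[
(a,b,c,d)=(-1,-1,2,5)
\]
is a solution with $(a,b)\neq0$. No $P$-extension of $\Q$ has this behaviour at $2$.

\medskip
Besides \cite{DLN17}, the closest earlier results are the following.
\begin{itemize}
\item Demeio \cite{Dme21} and Lagarde \cite{Lag25} gave further examples and explicit computations of transcendental obstructions to weak approximation on homogeneous spaces.
\item Nguyen \cite{Ngu26} found homogeneous spaces with a transcendental obstruction to the Hasse principle, and Nguyen--Wang \cite{NW26} found examples with perfect geometric stabilizers. These spaces have no rational point, so they are not of the form $X_G$.
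\end{itemize}
We are not aware of an earlier example of a constant group with a transcendental obstruction over $\Q$.

The commutator map of $P$ is the analogue for $p=2$ of one of Bogomolov's examples of order $p^7$ \cite{Bog88}. The squaring map is chosen so that $\beta$ is unramified already over $\Q$. Describing the Brauer classes of such groups over $\Q$ by quadratic forms, and evaluating them at $2$ through Hilbert symbols, is a technique of Miller--Santens \cite[\S\S3, 5]{MS26}, who apply it to partially unramified classes.

\subsection{Groups of small order}

The order of $P$ is best possible in two senses.

\begin{theorem}\label{thm:small}
\hfill
\begin{enumerate}
\item Let $K$ be a number field. The least order of a finite group with a transcendental obstruction over $K$ is $64$ if $\mu_8\subseteq K$, and $128$ otherwise.
\item Every group of order less than $128$ has the Grunwald property over some cyclotomic field. Hence $128$ is the least order of a group that has the Grunwald property over no number field.
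\end{enumerate}
\end{theorem}

\subsection{Perfect groups and verbal subgroups}

An algebraic class sees only the image of a local datum in $G^{\ab}$. The next theorem shows that a non-realizable datum can be trivial in much larger quotients.

\begin{theorem}\label{thm:deep}
In each of the following cases there is a finite group $G$ which, over every number field, has a non-realizable local datum supported on the places above $2$.
\begin{enumerate}
\item $G$ is perfect, and is an extension of any prescribed nontrivial finite perfect group by a $2$-group.
\item $G$ is solvable, and $G^{\ab}$ has any prescribed odd prime order.
\item $G$ is a $2$-group, and the datum takes values in the verbal subgroup $\mathbf w(G)$, where $\mathbf w$ is any prescribed nontrivial element of a free group.
\end{enumerate}
\end{theorem}

By (2), the coprimality hypothesis on $|G|$ in Neukirch's theorem cannot be replaced by the same hypothesis on $|G^{\ab}|$, over any number field. By (3), a non-realizable datum can lie arbitrarily far down the derived series of a $2$-group.

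\subsection{Outline of the paper}

In Section~\ref{sec:derivation}, we deduce Theorem~\ref{thm:main} from the computations of Section~\ref{sec:P}. In Section~\ref{sec:brauer}, we collect general facts about the Brauer group of $X_G$. In Section~\ref{sec:P}, we evaluate $\beta$ at all places and determine the unramified Brauer group of $X_P$. In Section~\ref{sec:small}, we study groups of order $64$ and prove Theorem~\ref{thm:small}. In Section~\ref{sec:deep}, we prove Theorem~\ref{thm:deep}.

\subsection{Notation}

All base fields have characteristic $0$, and $\Gamma_F$ is the absolute Galois group of $F$. For each place $v$ of $K$ we fix a decomposition group $\Gamma_{K_v}\subseteq\Gamma_K$. A finite place is \emph{dyadic} if it lies above $2$, and \emph{odd} otherwise.

We identify $H^1(F,\F_2)$ with $F^\times/F^{\times2}$, and from now on write this group additively. We also identify $H^2(F,\F_2)$ with $(\Br\,F)[2]$. If $F$ is a local field, we view $(\Br\,F)[2]$ as a subgroup of $\F_2$ and write $\ip{r}{s}\in\F_2$ for the cup product. This is a nondegenerate symmetric bilinear form.

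We put $[\gamma,\gamma']=\gamma\gamma'\gamma^{-1}\gamma'^{-1}$ and $G'=[G,G]$. For characters $\chi,\chi':G\to\F_2$, the alternating form $\chi\wedge\chi'$ sends $(\gamma,\gamma')$ to $\chi(\gamma)\chi'(\gamma')+\chi(\gamma')\chi'(\gamma)$.

Finally, $\Br^eX_G$ is the group of Brauer classes vanishing at the base point of $X_G$, and $\Br^e_{\un}X_G$ is its unramified subgroup. The latter is isomorphic to the unramified Brauer group modulo constants.

\section{Derivation of Theorem \ref{thm:main}}\label{sec:derivation}

A class $\mathcal A\in\Br^eX_G$ can be evaluated at any homomorphism $\varphi:\Gamma_F\to G$ with $F\supseteq K$, giving $\mathcal A(\varphi)\in\Br\,F$; see Section~\ref{sec:brauer}. We use the following result, which is due to Harpaz--Wittenberg \cite[Th\'eor\`eme~B]{HW20} for supersolvable groups and to Demeio \cite[Thm.~1.1]{Dme26} in general. Only Theorem~\ref{thm:small}(2) needs the general case.

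\begin{theorem}\label{thm:HW}
Let $G$ be a finite solvable group, and let $\varphi_v:\Gamma_{K_v}\to G$ be given for every place $v$ of $K$. Suppose that $\sum_v\inv_v\,\mathcal A(\varphi_v)=0$ for all $\mathcal A\in\Br^e_{\un}X_G$. Then $(\varphi_v)_{v\in S}$ is realizable for every finite set $S$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Proposition~\ref{prop:BrP}.

Let $\varphi:\Gamma_K\to P$ be a homomorphism. By Lemma~\ref{lem:nondyadic}, the class $\varphi^*\beta$ is trivial at every place that is not dyadic. By reciprocity, its invariants at the dyadic places sum to zero. So the data described in (2) are not realizable.

Conversely, let $(\varphi_v)_{v\in S}$ be any other datum. For each $\gamma\in P$, add to $S$ a new odd place, together with the unramified homomorphism sending Frobenius to $\gamma$. If $S$ contains all dyadic places, take $\varphi_v$ trivial for $v\notin S$. If $S$ omits a dyadic place $v_0$, take $\varphi_v$ trivial for $v\notin S\cup\{v_0\}$, and use Lemma~\ref{lem:dyadic} to choose $\varphi_{v_0}$ so that the dyadic invariants sum to zero. In both cases the family is orthogonal to $\beta$. By (1) and Theorem~\ref{thm:HW}, the enlarged datum is realizable. The image of a homomorphism realizing it meets every conjugacy class of $P$, and is therefore all of $P$. This proves (2).

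For (3), take a homomorphism with $\varphi_v^*\beta\ne0$ at one dyadic place, which exists by Lemma~\ref{lem:dyadic}, and the trivial homomorphism elsewhere. This family is not orthogonal to $\beta$. By (1), it is orthogonal to all algebraic unramified classes.
\end{proof}

\section{Brauer groups}\label{sec:brauer}

\subsection{General facts}

For a field $F\supseteq K$, the $G$-torsor $\SL_n\to X_G$ identifies the $\SL_n(F)$-orbits on $X_G(F)$ with the conjugacy classes of homomorphisms $\varphi:\Gamma_F\to G$. The variety $\SL_{n,\Kbar}$ has only constant units, and its Picard and Brauer groups are trivial. The Hochschild--Serre spectral sequence thus gives
\[
\Br\,X_G\cong H^2(G\times\Gamma_K,\Kbar^\times).
\]
Evaluation at a point of class $\varphi$ is pullback along the map $\Gamma_F\to G\times\Gamma_K$ given by $\varphi$ and restriction. Putting $\widehat G=\Hom(G,\Kbar^\times)$, we obtain an exact sequence
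\begin{equation}\label{eq:exact}
0\to H^1(K,\widehat G)\to \Br^eX_G\to H^2(G,\Kbar^\times),
\end{equation}
whose last map is base change to $\Kbar$. The value of $\alpha\in H^1(K,\widehat G)$ at $\varphi$ is the cup product of $\alpha$ with $\varphi^{\ab}\in H^1(F,G^{\ab})$. In particular, if $G^{\ab}$ is an elementary abelian $2$-group with basis of characters $\chi_1,\dots,\chi_m$, then the algebraic classes are the sums $\sum_i(r_i,\chi_i)$ with $r_i\in K^\times$. A class in $H^2(G,\F_2)=H^2(G,\mu_2)$ defines an element of $\Br^eX_G$ whose value at $\varphi$ is its pullback along $\varphi$.

We use two criteria for being unramified.

\begin{theorem}\label{thm:criteria}
\hfill
\begin{enumerate}
\item \textup{(Bogomolov \cite{Bog88})} The unramified Brauer group of $X_{G,\Kbar}$ is the subgroup $B_0(G)\subseteq H^2(G,\Kbar^\times)$ of classes that vanish on every abelian subgroup.
\item \textup{(Harari \cite[Th\'eor\`eme 2.1.1]{Har94})} A class $\mathcal A\in\Br^eX_G$ is unramified if and only if, for all but finitely many $v$, one has $\mathcal A(\varphi)=0$ for every $\varphi:\Gamma_{K_v}\to G$.
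\end{enumerate}
\end{theorem}

Here Harari's theorem is the ``if'' direction. The converse follows by spreading out a smooth compactification, since $\Br\,\mathcal O_v=0$.

\begin{lemma}\label{lem:tame}
Let $G$ be a finite $2$-group and $v$ an odd place with residue field of order $q$. Homomorphisms $\varphi:\Gamma_{K_v}\to G$ correspond to pairs $(\tau,\sigma)\in G^2$ with $\sigma\tau\sigma^{-1}=\tau^q$. For characters $\chi,\chi':G\to\F_2$ one has
\[
\varphi^*(\chi\cup\chi')=\frac{q-1}{2}\,\chi(\tau)\chi'(\tau)+(\chi\wedge\chi')(\tau,\sigma).
\]
If $r$ is a unit at $v$, then $\ip{r}{\chi\circ\varphi}$ is $0$ when $r$ is a square at $v$, and $\chi(\tau)$ otherwise.
\end{lemma}

\begin{proof}
Every $\varphi$ is tame, and $\tau,\sigma$ are the images of a generator of tame inertia and of a Frobenius lift. The basis of $H^1(K_v,\F_2)$ dual to these two generators consists of a uniformizer $\pi$ and a nonsquare unit $u$. The formulas follow from
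\begin{equation}\label{eq:tame}
\ip{\pi}{\pi}=\frac{q-1}{2},\qquad \ip{\pi}{u}=1,\qquad \ip{u}{u}=0.\qedhere
\end{equation}
\end{proof}

The next lemma is well known.

\begin{lemma}\label{lem:roots}
Let $G$ have exponent dividing $m$, and suppose that $\mu_m\subseteq K$. Then $\Br^e_{\un}X_G$ contains no nonzero algebraic class.
\end{lemma}

\begin{proof}
An algebraic class is a homomorphism $\alpha:\Gamma_K\to\widehat G$. Evaluating at $\gamma\in G$ gives a homomorphism $\alpha_\gamma:\Gamma_K\to\mu_m$. For $\psi:\Gamma_{K_v}\to\Z/m\Z$, the value of $\alpha$ at the homomorphism $\gamma^\psi$ is $\alpha_\gamma\cup\psi$. If $\alpha$ is unramified, then Theorem~\ref{thm:criteria}(2) and local duality show that $\alpha_\gamma$ is trivial at almost all places. By Chebotarev's theorem $\alpha_\gamma$ is trivial. This holds for every $\gamma$, so $\alpha=0$.
\end{proof}

\subsection{Alternating forms}

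For a finite abelian group $A$, taking commutators of lifts identifies $H^2(A,\Kbar^\times)$ with the group of alternating forms on $A$. If $A$ is an $\F_2$-vector space, the class coming from $\chi\cup\chi'$ corresponds to $\chi\wedge\chi'$.

\begin{lemma}\label{lem:alt}
Suppose that $G^{\ab}$ is an elementary abelian $2$-group, and let $\lambda$ be an alternating form on $G^{\ab}$.
\begin{enumerate}
\item The inflation of $\lambda$ to $H^2(G,\Kbar^\times)$ is zero if and only if $\lambda$ is the composite of the commutator map with a character of $G'/[G,G']$.
\item The inflation lies in $B_0(G)$ if and only if $\lambda$ vanishes on every pair of commuting elements of $G$.
\item If $G'$ is central, then every element of $B_0(G)$ is such an inflation.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the five-term exact sequence for $G'\trianglelefteq G$. Part (2) follows from the description of $H^2$ of an abelian group.

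For (3), let $\widetilde G$ be the central extension of $G$ by $\Kbar^\times$ attached to a class in $B_0(G)$. Commuting elements of $G$ have commuting lifts, so the preimage of $G'$ is central in $\widetilde G$. Since $\Kbar^\times$ is divisible, this preimage is $\Kbar^\times\times C$ for a subgroup $C$ mapping isomorphically to $G'$. Then $\widetilde G/C$ is a central extension of $G^{\ab}$ whose pullback to $G$ is $\widetilde G$.
\end{proof}

\section{The case of the group $P$}\label{sec:P}

The group $P$ is the central extension of $V$ by $W$ with cocycle $B$. Its commutator map is
\begin{equation}\label{eq:commP}
(b\wedge c,\ \ b\wedge d,\ \ a\wedge b+c\wedge d):V\times V\to W.
\end{equation}
These three forms are linearly independent, so $P'=W$ and $P^{\ab}=V$.

A homomorphism $\Gamma_F\to V$ is a quadruple of elements of $H^1(F,\F_2)$, which we again call $(a,b,c,d)$. It lifts to $P$ if and only if the pullback of $B$ is a coboundary, that is, if and only if \eqref{eq:system} holds. We then call the quadruple a \emph{solution}. The value of $\beta$ at any lift is $(a,b)$.

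\subsection{Local values of $\beta$}

\begin{lemma}\label{lem:nondyadic}
Let $F$ be a local field and $(a,b,c,d)$ a solution with $\ip ab=1$. Then $b,c,d$ are linearly independent. In particular, if $F$ is archimedean or has odd residue characteristic, then $\varphi^*\beta=0$ for all $\varphi:\Gamma_F\to P$.
\end{lemma}

\begin{proof}
Put $\gamma=\ip cc$ and $\delta=\ip dd$. The equations \eqref{eq:system} say that
\[
\ip bc=\delta,\qquad \ip bd=\gamma+\delta,\qquad \ip cd=1+\gamma+\delta.
\]
Suppose that $\gamma=\delta=0$. Then $c,d$ span a nondegenerate plane orthogonal to $b$. Since $\ip ab=1$, we have $b\neq0$, so $b$ lies outside this plane.

In general, the Gram determinant of $b,c,d$ in $\F_2$ is
\[
\ip bb\bigl(\gamma\delta+\ip cd\bigr)+\gamma\ip bd+\delta\ip bc
=\ip bb(1+\gamma)(1+\delta)+\gamma+\delta+\gamma\delta.
\]
This equals $1$ whenever $(\gamma,\delta)\neq(0,0)$, which proves the first assertion. For the fields in the second assertion, $H^1(F,\F_2)$ has dimension at most $2$.
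\end{proof}

\begin{lemma}\label{lem:dyadic}
Let $F$ be a finite extension of $\Q_2$. There are homomorphisms $\varphi_1,\varphi_2,\varphi_3:\Gamma_F\to P$ with
\[
\varphi_1^*\beta=1,\qquad \varphi_2^*\beta=\varphi_3^*\beta=0,\qquad \varphi_1^{\ab}+\varphi_2^{\ab}+\varphi_3^{\ab}=0.
\]
\end{lemma}

\begin{proof}
The space $H^1(F,\F_2)$ has dimension $n=[F:\Q_2]+2\ge3$. The map $r\mapsto\ip rr$ is linear, so its kernel has dimension at least $n-1>n/2$. By nondegeneracy, the form does not vanish identically on this kernel. Hence there are $c,d$ with $\ip cc=\ip dd=0$ and $\ip cd=1$.

As $n\geq3$, we can choose $b\neq0$ orthogonal to $c$ and $d$, and then $a$ with $\ip ab=1$. Each of
\[
(a,b,c,d),\qquad (a,0,c,0),\qquad (0,b,0,d)
\]
satisfies \eqref{eq:system}. We take $\varphi_1,\varphi_2,\varphi_3$ to be lifts of these three solutions.
\end{proof}

\subsection{The unramified Brauer group}

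\begin{proposition}\label{prop:BrP}
Over every number field $K$ one has $\Br^e_{\un}X_P=\{0,\beta\}$, and $\beta$ is not algebraic.
\end{proposition}

\begin{proof}
The class $\beta$ is unramified by Lemma~\ref{lem:nondyadic} and Theorem~\ref{thm:criteria}(2). By \eqref{eq:exact}, the following two steps complete the proof.

\emph{Step 1: $B_0(P)$ has order $2$ and is generated by the image of $\beta$.}
On every pair of vectors of $V$ we have the Pl\"ucker relation
\[
(a\wedge b)(c\wedge d)+(a\wedge c)(b\wedge d)+(a\wedge d)(b\wedge c)=0.
\]
On a commuting pair the three forms \eqref{eq:commP} vanish, so the relation gives $a\wedge b=c\wedge d=0$. On the other hand, if $e_a,e_b,e_c,e_d$ is the standard basis of $V$, then $(e_a,e_c)$ and $(e_a,e_d)$ lift to commuting pairs. The alternating forms vanishing on all commuting pairs therefore have the basis
\[
a\wedge b,\qquad c\wedge d,\qquad b\wedge c,\qquad b\wedge d.
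\]
By Lemma~\ref{lem:alt}, $B_0(P)$ is the quotient of this space by the span of the forms \eqref{eq:commP}. The quotient has order $2$ and is generated by $a\wedge b$.

\emph{Step 2: there is no nonzero algebraic unramified class.}
Let $\alpha=(r_1,a)+(r_2,b)+(r_3,c)+(r_4,d)$ be unramified, with $r_i\in K^\times$. Almost every place $v$ is odd, has all $r_i$ as units, and is such that $\alpha$ vanishes on all solutions over $K_v$. Fix such a place, and let $q,\pi,u$ be as in \eqref{eq:tame}.

The solutions $(\pi,0,0,0)$ and $(0,\pi,0,0)$ show that $r_1$ and $r_2$ are squares at $v$. By \eqref{eq:tame}, the following quadruples are also solutions:
\begin{align*}
&(0,0,\pi,0)\ \text{ and }\ (0,0,0,\pi) &&\text{if } q\equiv1 \bmod 4,\\
&(0,\pi+u,\pi,u)\ \text{ and }\ (0,\pi,u,\pi) &&\text{if } q\equiv3\bmod 4.
\end{align*}
In either case the values of $\alpha$ are $\ip{r_3}{\pi}$ and $\ip{r_4}{\pi}$, so $r_3$ and $r_4$ are squares at $v$. Each $r_i$ is thus a square at almost all places, hence a square in $K$, and $\alpha=0$.
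\end{proof}

\section{Groups of order less than $128$}\label{sec:small}

We rely on the known classification of small groups with $B_0\neq0$. Recall that an \emph{isoclinism} from $G_0$ to $G$ is a pair of isomorphisms $G_0/Z(G_0)\to G/Z(G)$ and $G_0'\to G'$ compatible with the commutator maps.

\begin{theorem}\label{thm:classification}
\hfill
\begin{enumerate}
\item The group $B_0(G)$ is trivial if $G$ is a $p$-group of order at most $p^4$ \cite{CK01} or has order $32$ \cite{CHKP08}.
\item The groups of order $64$ with $B_0(G)\neq0$ are pairwise isoclinic, and for each of them $B_0(G)$ has order $2$ \cite{CHKK10,JM14}; see also \cite{Hos16}.
\end{enumerate}
\end{theorem}

Restriction embeds the $p$-primary part of $B_0(G)$ into $B_0$ of a Sylow $p$-subgroup. Consequently,
\begin{equation}\label{eq:only64}
|G|<128\ \text{ and }\ B_0(G)\neq0\quad\Longrightarrow\quad |G|=64.
\end{equation}

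\subsection{A group of order $64$}

Let $D$ be the dihedral group of order $8$, generated by two involutions $g,h$, and put $\varepsilon=[g,h]$. Let
\[
G_0=\langle t\rangle\rtimes D,\qquad t^8=1,\quad gtg^{-1}=t^{-1},\quad hth^{-1}=t^5.
\]
Then $G_0$ has order $64$ and exponent $8$, and
\[
Z(G_0)=\langle t^4,\varepsilon\rangle,\qquad G_0'=\langle t^2\rangle\times\langle\varepsilon\rangle,\qquad [G_0,G_0']=\langle t^4\rangle.
\]
The abelianization is $\F_2^3$ with basis $t,g,h$. Let $x,y,z$ be the dual basis of characters. Modulo $\langle t^4\rangle$ the commutator map is bilinear, and is given by
\begin{equation}\label{eq:commG}
[\gamma,\gamma']\equiv (t^2)^{(x\wedge y)(\gamma,\gamma')}\,\varepsilon^{(y\wedge z)(\gamma,\gamma')}.
\end{equation}

\begin{lemma}\label{lem:G0}
The form $x\wedge z$ vanishes on commuting pairs of $G_0$, and defines a nonzero element of $B_0(G_0)$.
\end{lemma}

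\begin{proof}
Let $\gamma,\gamma'$ commute. By \eqref{eq:commG}, the forms $x\wedge y$ and $y\wedge z$ vanish on this pair. If $x\wedge z$ did not, then the images of $\gamma,\gamma'$ would span the plane $y=0$. But $\ker y=\langle t,h\rangle\times\langle\varepsilon\rangle$, and in this subgroup $[\gamma,\gamma']=(t^4)^{(x\wedge z)(\gamma,\gamma')}$. This is a contradiction. Since $x\wedge z$ is not in the span of $x\wedge y$ and $y\wedge z$, the second assertion follows from Lemma~\ref{lem:alt}.
\end{proof}

\begin{proposition}\label{prop:with}
If $\mu_8\subseteq K$, then $G_0$ has a transcendental obstruction over $K$.
\end{proposition}

\begin{proof}
At every odd place we have $q\equiv1\bmod8$, so the pairs $(\tau,\sigma)$ of Lemma~\ref{lem:tame} commute. By Lemmas~\ref{lem:tame} and~\ref{lem:G0}, the class $x\cup z$ vanishes on all of them. Hence it is unramified. By Lemma~\ref{lem:roots} there is no nonzero algebraic unramified class. It remains to find one local homomorphism on which $x\cup z$ is nonzero.

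Let $F$ be a dyadic completion of $K$, so that $n=[F:\Q_2]+2\geq6$. By Demushkin's theorem \cite[Thm.~7.5.12]{NSW08}, the maximal pro-$2$ quotient of $\Gamma_F$ has generators $s_1,\dots,s_n$ and the single relation
\[
s_1^{m}[s_1,s_2][s_3,s_4]\cdots[s_{n-1},s_n]=1,
\]
where $m$ is the number of $2$-power roots of unity in $F$. Since $[t,h]=[t^2,g]=t^4$, we get a homomorphism $\varphi:\Gamma_F\to G_0$ by sending $(s_3,s_4,s_5,s_6)$ to $(t,h,t^2,g)$ and the other generators to $1$.

In the central extension of $G_0^{\ab}$ by $\F_2$ with class $x\cup z$, the relator evaluated on any lifts of the images of the $s_i$ equals
\[
(x\wedge z)(t,h)+(x\wedge z)(t^2,g)=1.
\]
So $\varphi^{\ab}$ does not lift to this extension, and $\varphi^*(x\cup z)\neq0$.
\end{proof}

\subsection{Fields without the eighth roots of unity}

Let $G$ be any group of order $64$ with $B_0(G)\neq0$. By Theorem~\ref{thm:classification} and Lemma~\ref{lem:G0}, there is an isoclinism $(\theta,\theta')$ from $G_0$ to $G$. On $G_0'$ the maps $\theta$ and $\theta'$ agree modulo the centre. Since $Z(G_0)\subseteq G_0'$ and $|Z(G)|=4$, it follows that $Z(G)=\theta'(Z(G_0))\cong\F_2^2$, and that $\theta$ induces $G_0^{\ab}\cong G^{\ab}$.

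For the rest of this subsection, $t,g,h$ denote lifts to $G$ of the images of $t,g,h\in G_0$ under $\theta$. Likewise $s$ and $\varepsilon$ denote the images of $t^2,\varepsilon\in G_0'$ under $\theta'$, and $x,y,z$ are the corresponding characters of $G$. The isoclinism gives the following facts.
\begin{enumerate}
\item[(a)] $G'=\langle s\rangle\times\langle\varepsilon\rangle\cong\Z/4\Z\times\Z/2\Z$ and $Z(G)=\langle s^2,\varepsilon\rangle$. Formula \eqref{eq:commG} holds in $G$ modulo $\langle s^2\rangle$, with $s$ in place of $t^2$.
\item[(b)] The elements $t$ and $h$ commute with $s$, and every element with $y=1$ inverts $s$. Moreover $[h,t]=s^2$.
\item[(c)] We have $t^2\in sZ(G)$. Hence $t^4=s^2$, the order of $t$ is $8$, and $hth^{-1}=t^5$.
\item[(d)] If $\gamma=h$ or $y(\gamma)=1$, then $\gamma^2\in Z(G)$, as the same holds in $G_0$. In particular $\gamma^4=1$.
\end{enumerate}
The conditions in Lemma~\ref{lem:alt}(1) and (2) are preserved by the isoclinism. So $x\wedge z$ is the nonzero element of $B_0(G)$.

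\begin{proposition}\label{prop:without}
Let $G$ have order $64$ and $B_0(G)\ne0$. If $\mu_8\not\subseteq K$, then every class in $\Br^e_{\un}X_G$ is algebraic. If $K=\Q(i)$, then $\Br^e_{\un}X_G=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:exact}, an unramified class has the form
\[
\mathcal A=e\cdot(x\cup z)+(r_1,x)+(r_2,y)+(r_3,z),\qquad e\in\F_2,\quad r_i\in K^\times.
\]
For an odd place $v$ at which the $r_i$ are units, let $\chi_v$ be the sum of those characters among $x,y,z$ whose coefficient $r_i$ is a nonsquare at $v$. By Theorem~\ref{thm:criteria}(2) and Lemma~\ref{lem:tame}, for almost all $v$ we have
\begin{equation}\label{eq:test}
\chi_v(\tau)=e\left(\frac{q-1}2\,x(\tau)z(\tau)+(x\wedge z)(\tau,\sigma)\right)
\quad\text{whenever }\sigma\tau\sigma^{-1}=\tau^q.
\end{equation}
If $q\equiv1\bmod4$, then by (d) we may take $\sigma=1$ and $\tau\in\{g,h,tg\}$. These elements span $G^{\ab}$, so $\chi_v=0$ in this case.

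Suppose that $\mu_8\not\subseteq K$. By Chebotarev's theorem we can fix a place satisfying \eqref{eq:test} with $q\not\equiv1\bmod8$. We show that $e=0$.

If $q\equiv5\bmod8$, then $\chi_v=0$, and by (c) we may take $(\tau,\sigma)=(t,h)$. This gives $e=0$.

Now let $q\equiv3\bmod4$. Define $\kappa(\gamma)\in\F_2$ by $\gamma^2\equiv\varepsilon^{\kappa(\gamma)}$ modulo the normal subgroup $\langle s\rangle$. By (a), the group $G/\langle s\rangle$ is a central extension of $G^{\ab}$ by $\langle\varepsilon\rangle$ with commutator form $y\wedge z$. Hence, as a function on $G^{\ab}$, we have $\kappa=yz+\ell$ for a linear form $\ell$. There are two cases.

\emph{Case 1: $\ell(h)=0$.} Then $h^2\in Z(G)\cap\langle s\rangle=\langle s^2\rangle$. We can therefore label $h$ and $hs$ as $\tau_0$ and $\tau_1$ in such a way that $\tau_0^2=1$ and $\tau_1^2=s^2$. By (b), $t\tau_1t^{-1}=s^2\tau_1=\tau_1^{-1}$. Applying \eqref{eq:test} to $(\tau_0,1)$ gives $\chi_v(h)=0$, and applying it to $(\tau_1,t)$ gives $\chi_v(h)=e$. So $e=0$.

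\emph{Case 2: $\ell(h)=1$.} Let $\tau$ be any element with $y(\tau)=1$. By (a) and (b), we have $[h,\tau]\in\varepsilon\langle s^2\rangle$ and $[s,\tau]=s^2$. Both commutators are central. Since $\tau^{-2}\in\varepsilon^{\kappa(\tau)}\langle s^2\rangle$, there is a $j\in\{0,1\}$ such that $\sigma=h^{\kappa(\tau)}s^j$ satisfies $[\sigma,\tau]=\tau^{-2}$. Then $\sigma\tau\sigma^{-1}=\tau^{-1}=\tau^q$, and \eqref{eq:test} gives
\[
\chi_v(\tau)=e\,x(\tau)\bigl(z(\tau)+\kappa(\tau)\bigr)=e\,x(\tau)\,\ell(\tau).
\]
Sum this over $\tau\in\{g,gh,tg,tgh\}$. The left side sums to $0$, because $\chi_v$ is a character. The right side sums to $e\,(\ell(tg)+\ell(tgh))=e\,\ell(h)=e$. So $e=0$ again.

This proves the first assertion. If $K=\Q(i)$, then $e=0$, and every odd place has $q\equiv1\bmod4$. Thus $\chi_v=0$ for almost all $v$, so the $r_i$ are squares and $\mathcal A=0$.
\end{proof}

\subsection{Finishing the proof}

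\begin{proof}[Proof of Theorem \ref{thm:small}]
(1) A group with a transcendental obstruction has a non-algebraic unramified class, and so has $B_0\neq0$. By \eqref{eq:only64}, its order is $64$ or at least $128$. Order $64$ occurs when $\mu_8\subseteq K$, by Proposition~\ref{prop:with}, and does not occur otherwise, by Proposition~\ref{prop:without}. Order $128$ always occurs, by Theorem~\ref{thm:main}.

(2) Let $|G|<128$, and suppose first that $G$ is solvable. If $B_0(G)=0$, take $K=\Q(\mu_{\exp(G)})$. Otherwise take $K=\Q(i)$. Then $\Br^e_{\un}X_G=0$, by Lemma~\ref{lem:roots} or Proposition~\ref{prop:without} respectively. Theorem~\ref{thm:HW} shows that $G$ has the Grunwald property over $K$.

The remaining groups are $A_5$, $A_5\times\Z/2\Z$, $S_5$ and $\SL_2(\F_5)$. Take $K=\Q(\mu_{60})$. It suffices to find a faithful representation $U$ such that $K(U)^G$ is rational, since $X_G$ is then stably rational by the no-name lemma and so satisfies weak approximation. By Hilbert's Theorem~90, the field $K(U)^G$ is rational over $K(\mathbb P(U))^G$.

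The groups $S_5$ and $A_5\times\Z/2\Z$ are reflection groups, so their invariant rings are polynomial. The group $A_5$ has the same image in $\mathrm{PGL}_3$ as the reflection group $A_5\times\Z/2\Z$, so $\mathbb P(U)/A_5$ is a weighted projective plane. For $\SL_2(\F_5)$, take $U$ of dimension $2$ and apply L\"uroth's theorem.

The last assertion of (2) now follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Proof of Theorem \ref{thm:deep}}\label{sec:deep}

Let $H$ be a finite group, and let $P\wr H=P^H\rtimes H$, where $(h\cdot f)(\omega)=f(h^{-1}\omega)$. Suppose that $F$ is a local field and that $\varphi:\Gamma_F\to P^H$ has components $\varphi_\omega$ for $\omega\in H$. We put
\[
\mathbf b(\varphi):=\sum_{\omega\in H}\varphi_\omega^*\beta\in\F_2.
\]
Conjugation in $P\wr H$ permutes and conjugates the components, so it does not change $\mathbf b(\varphi)$.

\begin{lemma}\label{lem:wreath}
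Let $\psi:\Gamma_K\to P\wr H$ be a homomorphism with $\psi(\Gamma_{K_v})\subseteq P^H$ for all $v\mid2$. Then
\[
\sum_{v\mid2}\mathbf b\bigl(\psi|_{\Gamma_{K_v}}\bigr)=0.
\]
\end{lemma}

\begin{proof}
Write $\psi(\sigma)=(f_\sigma,h_\sigma)$. Let $E/K$ be the Galois extension cut out by $\sigma\mapsto h_\sigma$, and let $H_0\cong\Gal(E/K)$ be the image of this map. Every dyadic place of $K$ splits completely in $E$. For $\omega\in H$, the map $\psi_\omega:\Gamma_E\to P$, $\gamma\mapsto f_\gamma(\omega)$, is a homomorphism, and
\begin{equation}\label{eq:conj}
\psi_\omega(\sigma\gamma\sigma^{-1})=f_\sigma(\omega)\,\psi_{h_\sigma^{-1}\omega}(\gamma)\,f_\sigma(\omega)^{-1}
\qquad(\sigma\in\Gamma_K,\ \gamma\in\Gamma_E).
\end{equation}

By Lemma~\ref{lem:nondyadic} and reciprocity over $E$, the invariants of $\psi_\omega^*\beta$ at the dyadic places of $E$ sum to zero. The places above a dyadic place $v$ have decomposition groups $\sigma\Gamma_{K_v}\sigma^{-1}$, where $\sigma$ runs over representatives of $\Gal(E/K)$. So \eqref{eq:conj} gives
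\[
\sum_{v\mid2}\ \sum_{\omega'\in H_0\omega}\bigl(\psi_{\omega'}|_{\Gamma_{K_v}}\bigr)^*\beta=0.
\]
Summing over the cosets $H_0\omega$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:closure}
Let $T\leq H$ be a subgroup of order at least $3$, and let $N$ be its normal closure in $P\wr H$. Over every number field $K$, there is a local datum supported on the dyadic places which takes values in $N$ and is realizable neither for $N$ nor for $P\wr H$.
\end{proposition}

\begin{proof}
Choose distinct elements $1,\omega,\omega'$ of $T$. For $p\in P$ and $\eta\in H$, let $p_\eta\in P^H$ have component $p$ at $\eta$ and trivial components elsewhere. Conjugating $p_1$ by $\omega$ and by $\omega'$ shows that
\[
p_1\equiv p_\omega\equiv p_{\omega'}\pmod N.
\]
Since $p_\omega$ commutes with $p'_{\omega'}$ for all $p,p'\in P$, we get $[p,p']_1\in N$. Therefore
\begin{equation}\label{eq:inN}
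p_1\,p'_\omega\,p''_{\omega'}\in N\qquad\text{whenever } pp'p''\in P'.
\end{equation}

Fix a dyadic place $v_0$, and take $\varphi_1,\varphi_2,\varphi_3$ from Lemma~\ref{lem:dyadic} for $F=K_{v_0}$. Let $\varphi_{v_0}:\Gamma_{K_{v_0}}\to P^H$ have these as its components at $1,\omega,\omega'$, and trivial components elsewhere. By \eqref{eq:inN} it takes values in $N$, and $\mathbf b(\varphi_{v_0})=1$. Take $\varphi_v$ trivial at the other dyadic places. By Lemma~\ref{lem:wreath}, this datum is not realizable for $P\wr H$, and hence not for its subgroup $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deep}]
We apply Proposition~\ref{prop:closure} three times.

(1) Let $T=H$ be the prescribed perfect group, and let $G=N$. Then $G$ is an extension of $H$ by a $2$-group. It is generated by perfect subgroups, so it is perfect.

(2) Let $T=H=\Z/\ell\Z$ for the prescribed odd prime $\ell$, and let $G=N$. Then $G$ is an extension of $\Z/\ell\Z$ by a $2$-group, so it is solvable. It is generated by elements of order $\ell$, so $G^{\ab}\cong\Z/\ell\Z$.

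(3) Free groups are residually finite $2$-groups, so there is a finite $2$-group $H_1$ with $\mathbf w(H_1)\neq1$. Let $H=H_1\times H_1$, let $T=\mathbf w(H)$, and let $G=P\wr H$. Then $|T|\geq4$. The normal subgroup $\mathbf w(G)$ contains $T$, and hence contains $N$.
\end{proof}

\end{document}
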